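# On the one-pass quantum space complexity of frequency moments

Claude

*Autonomous unpublished manuscript*

## Abstract

A streaming algorithm reads a list of items once and keeps only a small memory. Its best-studied task is to estimate the frequency moment $F_p=\sum_i f_i^p$, where $f_i$ counts the occurrences of item $i\in[n]$. For $p>2$, classical algorithms need $\tilde\Theta(n^{1-2/p})$ bits, whether the items arrive in worst-case order or in random order. How much smaller can the memory be if it is quantum? We answer this question up to polylogarithmic factors.

Fix $p>2$ and a constant accuracy $\epsilon\le 1/3$, and consider streams of length $n$. Let $\mathsf Q^{\rm rand}_\epsilon(F_p)$ and $\mathsf Q^{\rm worst}_\epsilon(F_p)$ be the number of qubits needed in one pass under the two orders. We show:

1. If the order is uniformly random, then
$$\mathsf Q^{\rm rand}_\epsilon(F_p)=\tilde\Theta\big(n^{\max\{0,\,1-5/(2p)\}}\big).$$
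The quantum advantage is therefore polynomial for $p>5/2$ and **exponential** for $2<p\le 5/2$.

2. If the order is worst-case, then
$$\mathsf Q^{\rm worst}_\epsilon(F_p)=\Omega\big(n^{1-2/p}/\log n\big),$$
so the advantage is at most polylogarithmic, even though the stream contains no deletions.

## 1 Introduction

The streaming model measures the memory needed to process data that is too large to store. Its lower bounds are unconditional, which makes it a natural place to compare quantum and classical computation. The model has been organized around frequency moments since the work of Alon, Matias and Szegedy [AMS99].

An algorithm receives $x_1,\dots,x_m\in[n]$, one item at a time. Let $f_i$ be the number of positions holding $i$, and let $F_p=\sum_i f_i^p$. The algorithm must output a number in $(1\pm\epsilon)F_p$ with probability at least $1-\epsilon$. In the *worst-case order* model it must do so on every stream. In the *random order* model the frequencies are arbitrary, but the items are permuted uniformly at random. The latter model includes all streams of i.i.d. samples.

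We write $\mathsf R^{\rm worst}_\epsilon(F_p)$ and $\mathsf R^{\rm rand}_\epsilon(F_p)$ for the classical one-pass space complexities, and replace $\mathsf R$ by $\mathsf Q$ for the quantum ones. Section 2 gives the precise model. Throughout, $p>2$ is a fixed real number.

### Previous results

Take $m=\Theta(n)$ and a small constant $\epsilon$. Lower bounds from multi-party set disjointness [BJKS04, CKS03] and the algorithm of Indyk and Woodruff [IW05] give
$$\mathsf R^{\rm worst}_\epsilon(F_p)=\tilde\Theta(n^{1-2/p}).$$
For random order, the exponent in the lower bound rose from $1-3/p$ [CCM16] to $1-5/(2p)$ [AMOP08] and then to $1-2/p$ [LZ23]. Braverman, Garg, Li, Wang, Woodruff and Zhang [BGL+24] proved
$$\mathsf R^{\rm rand}_\epsilon(F_p)=\Omega(n^{1-2/p}). \tag{1.1}$$
Thus random order does not help a classical algorithm.

Quantum algorithms are known to help when many passes are allowed. Montanaro [Mon16] showed this for $F_0$, $F_2$ and $F_\infty$. Hamoudi and Magniez [HM19] estimated higher moments in $P$ passes with
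$$\tilde O(n^{1-2/p}/P^2)$$
qubits, which gives no saving at $P=1$. On the lower bound side, Jain, Radhakrishnan and Sen [JRS03] showed that $r$-round quantum protocols for multi-party disjointness communicate $\Omega(n/r^2)$ qubits. Through the usual reduction, a bound of this form gives at best the exponent $1-3/p$.

One-pass quantum advantages in worst-case order are known for problems built from communication separations [LG06, GKK+07], for triangle counting [Kal21], and for Max-DiCut [KPV24]. The Max-DiCut advantage disappears in random order [SSSV23]. Exponential advantages on random streams are recent:

- Zhao et al. [ZZN+26] obtain them for streams with correlated samples.
- Bouland, Ding and Jain [BDJ26] obtain them in uniformly random order for two search problems, Code Intersection and Optimal Polynomial Intersection.
- Voronova [Vor26] obtains one for a problem built from Hidden Matching.

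To our knowledge, the one-pass quantum complexity of $F_p$ on insertion-only streams has remained open under both orders. We determine it.

### Our results

**Theorem 1.** *For all $n,m$ and all $\epsilon\in(0,1/3]$,*
$$\mathsf Q^{\rm rand}_\epsilon(F_p)\le n^{\max\{0,\,1-5/(2p)\}}\cdot\mathrm{poly}\big(\log(nm)/\epsilon\big).$$

Combined with (1.1), this gives an exponential separation for $2<p\le5/2$. For example, $F_{5/2}$ can be estimated with $\mathrm{polylog}(n)$ qubits, while a classical algorithm needs $\Omega(n^{1/5})$ bits. We know of no earlier exponential advantage in uniformly random order for a classically studied estimation problem.

The exponent in Theorem 1 is optimal.

**Theorem 2.** *For $m=n$, we have $\mathsf Q^{\rm rand}_{1/3}(F_p)=\Omega(n^{1-5/(2p)})$.*

The random order is also necessary.

**Theorem 3.** *For $m=n$, we have $\mathsf Q^{\rm worst}_{1/3}(F_p)=\Omega(n^{1-2/p}/\log n)$.*

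Theorem 3 matches the classical algorithm of [IW05] up to polylogarithmic factors. All three results concern space. We make no claim about gate complexity.

### Proof overview

Consider a stream of length $n$ in which one item occurs $t\approx n^{1/p}$ times and the others occur about once.

For Theorem 1, we keep an amplitude for each item and add $1/t$ to it at each occurrence. The heavy item reaches amplitude $1$, while the light items contribute $n/t^2$ to the squared norm. A vector of squared norm $K$ can be stored as a coherent state in about $K\log n$ qubits, an encoding used for fingerprinting in [AL14]. So far this only matches the classical bound.

To do better, we make amplitudes expire. Each amplitude lives in a plane in which a reference direction turns through a right angle every $L$ steps. We project onto this direction at each occurrence of the item, and also once every $L$ steps. An item that stops occurring is erased within $2L$ steps.

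The heavy item is projected $t$ times, each time after an angle of about $n/(tL)$, so it loses only about $n^2/(tL^2)$ of its amplitude. This is the quantum Zeno effect [MS77]; see [TAHB15] for an earlier use in communication. Taking $L\approx n/\sqrt t$ reduces the squared norm to $L/t^2=n/t^{5/2}$. We handle general frequencies with level sets, as in [IW05].

For Theorems 2 and 3, one step resembles the idea of Boddu, Jain and Lin [BJL23], which builds on König and Terhal [KT08]. Under a product distribution, they replace the receiver's measurement, which depends on his input, by the pretty good measurement (PGM), which does not. They then bound the information in the message by its length. We use a PGM at every cut of a uniformly random stream, with the rest of the stream as the receiver's input.

The usual square-root PGM is too sensitive for this purpose. On two pure states at a small angle $\theta$, its advantage is of order $\theta$, while the information is of order $\theta^2\log(1/\theta)$. We use the variant of Beigi and Tomamichel [BT24], whose advantage is at most the relative entropy. It follows that, with $S$ qubits, the PGM's advantage on a typical symbol of age $w$ is $O(S/w)$. Summing information over past positions in this way follows [BGW20, BGL+24].

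For Theorem 2, we plant the heavy item at random positions. We evolve the final test backwards and track its inverse, a device suggested by Alberti's formula for fidelity [Alb83]. The PGM bounds the effect of each planted symbol, and the randomness of the positions limits how these effects add up.

For Theorem 3, the potential is the score of the PGM that tries to tell the planted stream from the uniform one. We plant one occurrence at a time and then wait. If the new occurrence raises the potential too much, the potential must fall when that occurrence is forgotten. The adversary waits exactly as long as this fall pays for the time spent.

### Organization

Section 2 contains the definitions and the facts we need. Sections 3, 4 and 5 prove Theorems 1, 2 and 3, respectively.

## 2 Preliminary

### Quantum information theory

Logarithms are natural unless a base is shown. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\mathrm D(\rho\|\sigma)=\mathrm{Tr}\,\rho(\ln\rho-\ln\sigma)$. The adjoint $\Lambda^*$ of a channel $\Lambda$ is unital and positive. It satisfies the Kadison–Schwarz inequality $\Lambda^*(Z)^2\le\Lambda^*(Z^2)$ for Hermitian $Z$. See [Wil17] for background.

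**Definition 1.** For $\omega>0$ and Hermitian $A,B$, let
$$\mathcal T_\omega(A)=\int_0^\infty(\omega+u)^{-1}A(\omega+u)^{-1}\,du,\qquad \langle A,B\rangle_\omega=\mathrm{Tr}\,A\,\mathcal T_\omega(B),\qquad \|A\|_\omega^2=\langle A,A\rangle_\omega .$$

**Fact 1.**

(a) $\langle A,\omega\rangle_\omega=\mathrm{Tr}A$. The second derivative of $\omega\mapsto\mathrm{Tr}\,\omega\ln\omega$ in directions $A,B$ is $\langle A,B\rangle_\omega$.

(b) If $\omega\ge c\,\omega'$ with $c>0$ and $\omega'>0$, then $\|A\|_\omega^2\le\|A\|_{\omega'}^2/c$.

(c) (Petz [Pet96].) If $\Lambda$ is a channel and $\Lambda(\omega)>0$, then $\|\Lambda(A)\|_{\Lambda(\omega)}\le\|A\|_\omega$.

(d) For positive definite states,
$$\mathrm D(\rho\|\sigma)=\int_0^1(1-\mu)\,\|\rho-\sigma\|^2_{(1-\mu)\sigma+\mu\rho}\,d\mu .$$

*Proof.* Part (a) holds because $\mathcal T_\omega$ is the derivative of $\ln$ at $\omega$ and $\mathcal T_\omega(\omega)=I$. For (b), use $(\omega+u)^{-1}\le(c\omega'+u)^{-1}$, note that $\mathrm{Tr}(APAP)$ is monotone in $P\ge0$, and rescale $u$. Part (d) is Taylor's formula together with (a). ∎

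**Definition 2 (Pretty good measurement [BT24]).** For positive operators $\omega_k$ with sum $\omega>0$, the PGM has POVM elements $\mathcal T_\omega(\omega_k)$. For positive definite states $\sigma,\sigma'$, let $\tau=(\sigma+\sigma')/2$ and
$$\delta(\sigma,\sigma')=\|\sigma-\tau\|_\tau^2 .$$
With equal priors, the PGM identifies the state with probability $(1+\delta)/2$. We call $\delta\in[0,1]$ its *advantage*. By Fact 1(c), channels do not increase it.

The next fact says that the PGM is bounded by information, and that it controls every other test.

**Fact 2 (Near-optimality of the PGM).** Let $\delta=\delta(\sigma,\sigma')$.

(a) $\delta\le \mathrm D(\sigma'\|\sigma)$.

(b) If $Z$ is Hermitian and $Z\le zI$ with $z\ge0$, then
$$\mathrm{Tr}(\sigma'-\sigma)Z\le4\sqrt{\delta\,\mathrm{Tr}\,\sigma Z^2}+4z\delta .$$

*Proof.* We have $(1-\mu)\sigma+\mu\sigma'\le2\tau$. By Fact 1(b), the squared norm in Fact 1(d) is at least $\frac12\|\sigma'-\sigma\|_\tau^2=2\delta$. Integrating gives (a).

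For (b), we have $(1-\mu)\tau+\mu\sigma\ge(1-\mu)\tau$, so Fact 1(b,d) gives $\mathrm D(\sigma\|\tau)\le\delta$. The same holds for $\sigma'$. Recall the standard inequalities
$$\mathrm D(\rho\|\tau)\ge-2\ln\mathrm{Tr}\sqrt\rho\sqrt\tau\ge\|\sqrt\rho-\sqrt\tau\|_F^2 .$$
They show that $e=\sqrt{\sigma'}-\sqrt\sigma$ has $\|e\|_F\le2\sqrt\delta$. Now write $\sigma'-\sigma=e\sqrt\sigma+\sqrt\sigma e+e^2$. Apply Cauchy–Schwarz to the first two terms and $Z\le zI$ to the third. ∎

**Fact 3 (Holevo bound [Wil17]).** If $X_1,\dots,X_j$ are independent classical random variables and $M$ is an $S$-qubit register, then
$$\sum_a\mathrm I(X_a:M)\le\mathrm I(X_1\cdots X_j:M)\le S .$$
Moreover, $\mathrm I(X_a:M)=\mathbb E_{i\leftarrow X_a}\mathrm D(\sigma^{a,i}\|\sigma)$, where $\sigma$ is the state of $M$ and $\sigma^{a,i}$ is its state given $X_a=i$.

**Fact 4 (Coherent states [WPG+12]).** For $v\in\mathbb R^N$, let $|v\rangle$ be the product of $N$ single-mode coherent states with amplitudes $v_k$.

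(a) Measuring the photon numbers gives independent Poisson variables with means $v_k^2$.

(b) For every orthogonal projection $C$ and every $e\in\mathbb R^N$, there is a channel that maps $|v\rangle$ to $|Cv+e\rangle$ for all $v$.

(c) The subspace with at most $K$ photons has dimension $\binom{N+K}{K}\le(N+1)^K$.

The channel in (b) rotates the modes, replaces some of them by the vacuum, rotates back and displaces.

### One-pass streaming

**Definition 3.** An $S$-qubit algorithm for given $n,m$ consists of an initial state $\sigma_0$, channels $\Phi_{j,x}$ on $S$ qubits for $j\in[m]$ and $x\in[n]$, and a final measurement. At step $j$ it applies $\Phi_{j,x_j}$. Classical memory counts towards $S$.

Each channel can be implemented with $O(S)$ ancillas, so charging for work space changes only constant factors.

**Fact 5 (Memory compression).** Let $v^0=0\in\mathbb R^N$ and $v^j=C_{j,x_j}v^{j-1}+e_{j,x_j}$ for $j\le m$, where each $C_{j,x}$ is an orthogonal projection. For every integer $K\ge1$ there is an algorithm with $O(K\log(N+1))$ qubits that outputs $N$ nonnegative integers with sum at most $K$.

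On every stream with $\max_j\|v^j\|^2\le K/8$, the output is within total variation distance $2m2^{-K/2}$ of independent Poisson variables with means $(v^m_k)^2$.

*Proof.* At each step, apply the channel from Fact 4(b). Then test whether there are at most $K$ photons, and reset to the vacuum if not. By Fact 4(c), this is a channel on $O(K\log(N+1))$ qubits.

On the ideal state $|v^j\rangle$, the test fails with probability at most $(e/8)^K\le2^{-K}$. It therefore moves that state by at most $2\cdot2^{-K/2}$ in trace distance. Channels contract trace distance, so these errors add. At the end, measure the photon numbers. ∎

The *uniform stream* has independent uniform symbols. For a given algorithm, let $\Lambda_j=\mathbb E_x\Phi_{j,x}$ and $\sigma_j=\Lambda_j(\sigma_{j-1})$. For $j\ge a$, let $\sigma_j^{a,i}$ be the state at time $j$ conditioned on $x_a=i$. For $j>m$, take all channels to be the identity.

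**Fact 6 (Forgetting).** Suppose all these states are positive definite. There is an item $i$ with the following property. For $a,w\in[m]$, define
$$\delta_a(w)=\delta\big(\sigma_{a+w-1},\sigma^{a,i}_{a+w-1}\big),\qquad c_a=\sum_{w=1}^m\delta_a(w).$$
Then $\delta_a(w)$ is nonincreasing in $w$, and
$$\sum_{a=1}^mc_a\le2mS,\qquad\delta_a(w)\le c_a/w .$$

*Proof.* The same channels act on both states after time $a$, which gives monotonicity and hence the last inequality. For each time $j<2m$, Facts 2(a) and 3 give
$$\mathbb E_i\sum_{a\le\min\{j,m\}}\delta(\sigma_j,\sigma_j^{a,i})\le S .$$
Sum over $j$, and choose an $i$ for which the sum is at most its mean. ∎

**Fact 7 (Reduction to testing).** There is a constant $C$, depending on $p$, such that the following holds for $m=n$ large and $t=\lceil Cn^{1/p}\rceil$. Call a distribution on streams *heavy* if some fixed item has frequency at least $t/4$ with probability at least $0.99$.

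An $S$-qubit algorithm for $F_p$ with $\epsilon=1/3$ gives an $S$-qubit *tester*, all of whose states are positive definite. The tester accepts the uniform stream with probability at most $2/5$. It accepts every heavy distribution with probability at least $3/5$. In the random order model, this last guarantee is for heavy distributions that are invariant under permuting positions.

*Proof.* In the uniform stream each $f_i$ is binomial with mean $1$, so $\mathbb EF_p\le C'n$ for a constant $C'$. Thus $F_p\le100C'n$ with probability at least $0.99$. Choose $C$ so that $(t/4)^p\ge400C'n$, and accept when the estimate exceeds $200C'n$. Both error probabilities are at most $1/3+0.01$. For random order we use that a permutation-invariant distribution is a mixture of randomly ordered streams.

Finally, at the start and after each step, replace the memory by the maximally mixed state with probability $1/(100(m+1))$. This makes all states positive definite and adds at most $0.01$ to the error. ∎

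## 3 Random order upper bound proof

We recall the statement.

**Theorem 1.** *For all $n,m$ and all $\epsilon\in(0,1/3]$,*
$$\mathsf Q^{\rm rand}_\epsilon(F_p)\le n^{\max\{0,\,1-5/(2p)\}}\cdot\mathrm{poly}\big(\log(nm)/\epsilon\big).$$

*Proof.* In this section, $\tilde O$ hides factors polynomial in $\log(nm)/\epsilon$. For a large constant $C$ depending on $p$, set
$$\eta=\frac{\epsilon}{C\ln(2m)},\qquad\ell=2\ln\frac{2nm^2}{\eta}.$$
Let $t_0$ be the least power of two that is at least $\ell/\eta^2$.

**Typical orders.** Call the order *typical* if the following holds for every item $i$ and every interval $J\subseteq[m]$. The number $k$ of occurrences of $i$ in $J$ satisfies
$$|k-\mu|\le\sqrt{\ell\mu}+\ell,\qquad\text{where }\mu=f_i|J|/m .$$
Bernstein's inequality applies to sampling without replacement [Hoe63]. By a union bound, the order is typical with probability at least $1-\eta$. We fix a typical order.

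Let $h_i$ count the occurrences of $i$ among the first $\lfloor m/2\rfloor$ positions, and let $\hat f_i=2(f_i-h_i)$. Always $\hat f_i\le2f_i$. Typicality gives three more properties:

- **(T1)** An interval of length at most $L$ contains at most $2f_iL/m+2\ell$ occurrences of $i$.
- **(T2)** An interval with no occurrence of $i$ has length at most $3\ell m/f_i$.
- **(T3)** If $f_i\ge t_0/2$, then $2h_i$ and $\hat f_i$ both lie in $(1\pm O(\eta))f_i$.

Put $\psi(f)=\max\{f^p-t_0^p,0\}$, so that
$$F_p=\sum_i\min\{f_i,t_0\}^p+\sum_i\psi(f_i). \tag{3.1}$$

**The first sum.** We use the classical estimator of [AMS99]. Pick a uniform position, and let $r$ count the occurrences of its item from that position onwards. The variable
$$m\big(\min\{r,t_0\}^p-\min\{r-1,t_0\}^p\big)$$
is unbiased for the first sum and lies in $[0,mt_0^p]$. Since $m\le F_p$, the mean of $\lceil t_0^{2p}/\eta^3\rceil$ independent copies is within $\eta F_p$ of the sum, with probability at least $1-\eta$. This takes $\tilde O(1)$ bits.

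**The second sum.** Suppose for now that we know a number $\bar F\ge F_p$. A *level* is a power of two $t$ with $t_0\le t\le2\min\{m,\bar F^{1/p}\}$. For each level, set
$$\theta_t^2=\frac{t^{p-2}}{\eta^3\bar F},\qquad L=\Big\lceil m\sqrt{\ell/(\eta t)}\Big\rceil,\qquad\phi_j=\Big(\cos\frac{\pi j}{2L},\ \sin\frac{\pi j}{2L}\Big).$$
Since $t\le2m$, we have $L=\tilde O(m/\sqrt t)$.

The level has a vector $v_i\in\mathbb R^2$ for each item, initially zero. At each step $j\le m/2$ it performs two updates:

1. If $L$ divides $j$, replace every $v_i$ by $\langle\phi_j,v_i\rangle\phi_j$.
2. For $i=x_j$, replace $v_i$ by $(\langle\phi_j,v_i\rangle+\theta_t)\phi_j$.

These updates have the form required by Fact 5, with $N=2n$.

Call $j$ an *event* for $i$ if $x_j=i$ or $L$ divides $j$, including $j=0$. After an event, $v_i$ is a nonnegative multiple of $\phi_j$. If the next event comes $d$ steps later, then $d\le L$. That event multiplies $\|v_i\|$ by $\cos(\pi d/2L)$, and then adds $\theta_t$ if it is an occurrence of $i$. In particular, $\|v_i\|\le\theta_tf_i$ at all times.

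**Claim 1.** *If $f_i\ge t/2$, then $\|v_i\|=(1\pm O(\eta))\,\theta_tf_i/2$ at the end of the first half.*

By (T2), each gap $d$ between events is at most $4\ell m/f_i\le8\ell m/t$. The gaps sum to at most $m$. Therefore
$$\prod_d\cos\frac{\pi d}{2L}\ \ge\ 1-\frac{\pi^2}{8L^2}\sum_dd^2\ \ge\ 1-\frac{\pi^2\ell m^2}{tL^2}\ \ge\ 1-\pi^2\eta .$$
Thus $(1-\pi^2\eta)\theta_th_i\le\|v_i\|\le\theta_th_i$, and (T3) proves the claim.

**Claim 2.** *At all times, $\sum_i\|v_i\|^2=\tilde O(n^{\max\{0,1-5/(2p)\}})$.*

The items with $f_i\ge t$ contribute at most
$$\sum_{f_i\ge t}\theta_t^2f_i^2\le\sum_i\frac{f_i^p}{\eta^3\bar F}\le\eta^{-3}.$$

For the remaining items, divide time into epochs $(rL,(r+1)L]$. By (T1), an epoch contains at most $k_i=2f_iL/m+2\ell$ occurrences of $i$. A complete epoch therefore has at most $k_i+1$ gaps, and they sum to $L$. Since $\cos x\le e^{-x^2/2}$ on $[0,\pi/2]$, Cauchy–Schwarz bounds the product of their cosines by $e^{-1/(k_i+1)}$.

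Each epoch adds at most $\theta_tk_i$ to $\|v_i\|$. Hence, at all times,
$$\|v_i\|\le\frac{\theta_tk_i}{1-e^{-1/(k_i+1)}}+\theta_tk_i\le4\theta_tk_i^2 .$$

If $i$ is absent for a complete epoch, then $v_i$ is multiplied by $\cos(\pi/2)=0$. So at most $2L$ of the vectors are nonzero at any time. It follows that
$$\sum_{f_i<t}\|v_i\|^2\le O(\theta_t^2)\Big(L\ell^4+\sum_{f_i<t}(f_iL/m)^4\Big)\le\tilde O(1)\,\frac{t^{p-5/2}}{\bar F}\Big(m+\sum_{f_i<t}f_i^{5/2}\Big). \tag{3.2}$$
The last step uses $f_i^4/t^2\le f_i^{5/2}/\sqrt t$ for $f_i<t$.

If $p\le5/2$, then $t^{p-5/2}m\le m\le\bar F$, and $t^{p-5/2}f_i^{5/2}\le f_i^p$ for $f_i<t$. So (3.2) is $\tilde O(1)$.

If $p>5/2$, Hölder's inequality bounds the last bracket by $2F_{5/2}\le2n^{1-5/(2p)}\bar F^{5/(2p)}$. Also $t^{p-5/2}\le2^p\bar F^{1-5/(2p)}$. So (3.2) is $\tilde O(n^{1-5/(2p)})$. This proves the claim.

**The estimator.** Run each level on the first half of the stream using Fact 5. Take $K$ to be eight times the bound in Claim 2 plus $4\ell$, rounded up. Let $N_{t,i}$ be the number of photons found in the two modes of item $i$ at level $t$.

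Up to a total variation error of $O(\eta)$ over all levels, the $N_{t,i}$ are independent Poisson variables with means $\|v_i\|^2$. At most $K$ items are found at each level. Count these items exactly in the second half, which gives their $\hat f_i$. Compute
$$\hat H=\sum_t\ \sum_{i:\ t\le\hat f_i<2t}N_{t,i}\,\frac{4\psi(\hat f_i)}{\theta_t^2\hat f_i^2}.$$

We analyze $\hat H$ under the Poisson law. Each item with $\hat f_i\ge t_0$ appears at exactly one level, and there $f_i\ge t/2$. By Claim 1 and (T3), its expected contribution is $(1\pm O(\eta))\psi(\hat f_i)$.

If $f_i\ge t_0/2$, then $|\psi(\hat f_i)-\psi(f_i)|=O(\eta)f_i^p$. For the other items both values are zero. Hence
$$\mathbb E\hat H=\sum_i\psi(f_i)\pm O(\eta)F_p .$$
Each coefficient in $\hat H$ is at most $4(2t)^{p-2}/\theta_t^2=2^p\eta^3\bar F$. Therefore
$$\mathrm{Var}\,\hat H\le2^p\eta^3\bar F\cdot\mathbb E\hat H=O(\eta^3\bar F^2).$$
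By Chebyshev's inequality and (3.1), we obtain an estimate of $F_p$ with additive error $O(\eta)\bar F$, except with probability $O(\eta)$.

**Removing the knowledge of $\bar F$.** Run the procedure in parallel for every power of two $\bar F\le2m^p$. Use the same photon cap $K$ in every run, so that the space bound holds even when $\bar F<F_p$. Output the estimate of the largest $\bar F$ whose estimate is at least $\bar F/4$.

With probability $1-O(\eta\ln(2m))$, all runs with $\bar F\ge F_p$ are accurate. The smallest such $\bar F$ is below $2F_p$, so it passes the test. The selected run therefore has $\bar F\ge F_p$. Since that run is accurate and passes the test, it also has $\bar F\le8F_p$. Its error is thus $O(\eta)F_p$.

For $C$ large enough, both the relative error and the failure probability are at most $\epsilon$. There are $O(\log^2(2m))$ pairs $(\bar F,t)$, each using $O(K\log(nm))$ qubits. ∎

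## 4 Random order lower bound proof

We recall the statement.

**Theorem 2.** *For $m=n$, we have $\mathsf Q^{\rm rand}_{1/3}(F_p)=\Omega(n^{1-5/(2p)})$.*

*Proof.* Take the tester and the number $t$ from Fact 7, and let $E$ be its accepting POVM element. Take the item $i$ from Fact 6, and abbreviate $\Phi_j=\Phi_{j,i}$ and $\sigma_j^a=\sigma_j^{a,i}$. Put
$$q=t/m\le1/2,\qquad\kappa=q^2mS=t^2S/m .$$

Consider the stream whose symbols independently equal $i$ with probability $q$ and are otherwise uniform. This is the needle distribution of [AMOP08, BGL+24]. It is heavy and permutation-invariant. Its $j$-th step applies the channel $\Gamma_j=(1-q)\Lambda_j+q\Phi_j$.

Define
$$Y_m=2I-E,\qquad Y_{j-1}=\Gamma_j^*(Y_j),\qquad R_j=Y_j^{-1}.$$
For $j>m$, set $Y_j=Y_m$. Then $I\le Y_j\le2I$ and $I/2\le R_j\le I$.

The tester accepts the needle stream with probability at least $3/5$, so $\mathrm{Tr}\,\sigma_0Y_0\le7/5$. Jensen's inequality gives $\mathrm{Tr}\,\sigma_0R_0\ge5/7$. On the other hand $R_m\le(I+E)/2$, so $\mathrm{Tr}\,\sigma_mR_m\le7/10$. Thus
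$$\mathrm{Tr}\,\sigma_0R_0-\mathrm{Tr}\,\sigma_mR_m\ge1/70. \tag{4.1}$$

Let
$$G_j=\Gamma_j^*(R_j)-R_{j-1},\qquad H_j=\Phi_j^*(R_j)-R_{j-1}.$$
Both vanish for $j>m$, and $\|H_j\|\le1/2$.

**Claim 3.** *$G_j\ge qH_j^2$.*

Write $\Phi_j^*(\cdot)=V^\dagger(\cdot\otimes I)V$ for an isometry $V$, and let $T=(R_j\otimes I)V-VR_{j-1}$. Since $Y_j\ge I\ge0$ and $VV^\dagger\le I$,
$$\Phi_j^*(R_j)-2R_{j-1}+R_{j-1}\Phi_j^*(Y_j)R_{j-1}=T^\dagger(Y_j\otimes I)T\ \ge\ T^\dagger VV^\dagger T=H_j^2 .$$
By the same argument, the left side is positive semidefinite when $\Phi_j$ is replaced by $\Lambda_j$. Average the two inequalities with weights $q$ and $1-q$. Since $\Gamma_j^*(Y_j)=R_{j-1}^{-1}$, the averaged left side is $G_j$. This proves the claim.

Set $g_j=\mathrm{Tr}\,\sigma_{j-1}G_j\ge0$ and $g=\sum_jg_j$. For $a,w\in[m]$, let
$$P_a(w)=\mathrm{Tr}\big(\sigma^a_{a+w-1}-\sigma_{a+w-1}\big)R_{a+w-1}.$$
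Since $\Gamma_j(\sigma_{j-1})=\sigma_j+q(\sigma_j^j-\sigma_j)$, we have
$$g_j=\mathrm{Tr}\,\sigma_jR_j-\mathrm{Tr}\,\sigma_{j-1}R_{j-1}+qP_j(1).$$
Summing over $j\le m$ and using (4.1) gives
$$g+\frac1{70}\le q\sum_{a=1}^mP_a(1). \tag{4.2}$$

We bound the right side one time scale at a time. Let $\Lambda_{u\to v}=\Lambda_v\circ\cdots\circ\Lambda_{u+1}$ and $g_{u,v}=\sum_{u<j\le v}g_j$.

**Claim 4.** *For $v=u+w$, the operator $Z=R_u-\Lambda_{u\to v}^*(R_v)$ satisfies*
$$Z\le qwI,\qquad\mathrm{Tr}\,\sigma_uZ^2\le16(1+qw)\,g_{u,v}.$$

The definitions give $R_{j-1}-\Lambda_j^*(R_j)=(qH_j-G_j)/(1-q)$. Telescoping yields $Z=B-A$, where
$$B=\frac q{1-q}\sum_{u<j\le v}\Lambda^*_{u\to j-1}(H_j),\qquad A=\frac1{1-q}\sum_{u<j\le v}\Lambda^*_{u\to j-1}(G_j)\ \ge\ 0 .$$
We have $\|B\|\le qw$, which gives the first assertion.

The triangle inequality, Kadison–Schwarz and Claim 3 give
$$\|B\sqrt{\sigma_u}\|_F\le2q\sum_{u<j\le v}\sqrt{\mathrm{Tr}\,\sigma_{j-1}H_j^2}\le2\sqrt{qw\,g_{u,v}} .$$
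Since $\|Z\|\le1/2$, we also have $\|A\|\le1/2+qw$. As $A\ge0$,
$$\|A\sqrt{\sigma_u}\|_F^2\le\|A\|\,\mathrm{Tr}\,\sigma_uA\le(1+2qw)\,g_{u,v}.$$
Adding the two Frobenius norms proves the claim.

Now let $2w\le m$. Apply Fact 2(b) and Claim 4 with $u=a+w-1$ and $v=a+2w-1$:
$$P_a(w)-P_a(2w)=\mathrm{Tr}(\sigma_u^a-\sigma_u)Z\le16\sqrt{(1+qw)\,\delta_a(w)\,g_{u,v}}+4qw\,\delta_a(w).$$
Fact 6 gives $\sum_a\delta_a(w)\le2mS/w$. Each $g_j$ appears in $g_{u,v}$ for at most $w$ values of $a$. By Cauchy–Schwarz,
$$q\sum_a\big(P_a(w)-P_a(2w)\big)\le16\sqrt{2\kappa g(1+qw)}+8\kappa. \tag{4.3}$$

Let $W$ be the power of two with $m/(2\sqrt t)<W\le m/\sqrt t$. Fact 2(b) gives $P_a(W)\le8\sqrt{\delta_a(W)}$. Using Fact 6 again,
$$q\sum_aP_a(W)\le8q\sqrt{2m^2S/W}\le16\sqrt{\kappa\sqrt t}. \tag{4.4}$$

Sum (4.3) over $w=1,2,4,\dots,W/2$, and add (4.4). There are at most $\log_2m$ values of $w$, and $\log_2m\le t^{1/4}$ for large $n$. Since $qW\le\sqrt t$,
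$$\sum_w\sqrt{1+qw}\le\log_2m+3\sqrt{qW}\le4t^{1/4}.$$
With $\beta=\kappa\sqrt t$, inequality (4.2) becomes
$$g+\frac1{70}\le64\sqrt{2\beta g}+8\beta+16\sqrt\beta\le g+2056\beta+16\sqrt\beta .$$
Hence $\beta=\Omega(1)$. That is, $S=\Omega(m/t^{5/2})=\Omega(n^{1-5/(2p)})$. ∎

## 5 Worst-case order proof

The classical reduction cannot prove Theorem 3. In that reduction, $t$ players hold sets of size $O(n/t)$. The sets are either pairwise disjoint, or share one element and are otherwise disjoint.

Let each of the first $t-1$ players erase the amplitudes outside her set and add $2/(t-1)$ to those inside it. The squared norm stays below $4+O(n/t^3)$. The last player measures and checks whether a detected item lies in her set. By Fact 5, this solves the problem with $\tilde O(1+n/t^3)$ qubits per player. A hard stream must therefore have less regular arrival times.

**Theorem 3.** *For $m=n$, we have $\mathsf Q^{\rm worst}_{1/3}(F_p)=\Omega(n^{1-2/p}/\log n)$.*

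*Proof.* Let $\chi(\lambda)=\lambda^2(1-\lambda)^2$ on $[0,1]$. Both $\chi$ and $\chi'$ vanish at the endpoints, and
$$|\chi'|\le2\sqrt\chi,\qquad|\chi''|\le2,\qquad\int_0^1\chi=\frac1{30}.$$
For positive definite states, define
$$\Psi(\rho,\sigma)=\int_0^1\chi(\lambda)\Big(\|\rho\|^2_{\sigma+\lambda\rho}-\frac1{1+\lambda}\Big)d\lambda=\int_0^1\frac{\chi(\lambda)}{(1+\lambda)^2}\,\|\rho-\sigma\|^2_{\sigma+\lambda\rho}\,d\lambda .$$
The two expressions agree by Fact 1(a), because $\rho-\sigma=(1+\lambda)\rho-(\sigma+\lambda\rho)$.

The PGM for the pair $(\sigma,\lambda\rho)$ recognizes $\rho$ with probability $\lambda\|\rho\|^2_{\sigma+\lambda\rho}$. So $\Psi$ is its gain over blind guessing, averaged over the prior.

The potential $\Psi$ is nonnegative, vanishes when $\rho=\sigma$, and does not increase under channels. Suppose a two-outcome measurement has acceptance probabilities on $\rho$ and $\sigma$ that differ by at least $1/5$. Applying Fact 1(c) to it gives $\|\rho-\sigma\|^2_{\sigma+\lambda\rho}\ge4/(25(1+\lambda))$, and so
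$$\Psi(\rho,\sigma)\ge1/1500. \tag{5.1}$$

For positive definite states $\rho,\sigma,\sigma'$, put $\tau=(\sigma+\sigma')/2$, $\Delta=\sigma-\tau$ and $\delta=\delta(\sigma,\sigma')=\|\Delta\|_\tau^2$. Define
$$J(\rho,\sigma,\sigma')=-\int_0^1\chi'(\lambda)\,\langle\rho,\Delta\rangle_{\tau+\lambda\rho}\,d\lambda .$$

**Claim 5.** *$\Psi(\rho,\sigma)\le\Psi(\rho,\tau)+J(\rho,\sigma,\sigma')+2\delta$.*

Let $\omega=\tau+\mu\Delta+\lambda\rho$ and $\xi(\lambda,\mu)=\mathrm{Tr}\,\omega\ln\omega$. By Fact 1(a), the function $h(\mu)=\Psi(\rho,\tau+\mu\Delta)$ equals $\int\chi\,\partial_\lambda^2\xi\,d\lambda$ minus a constant. Differentiate in $\mu$ and integrate by parts in $\lambda$:
$$h'(\mu)=-\int_0^1\chi'\,\langle\rho,\Delta\rangle_\omega\,d\lambda,\qquad h''(\mu)=\int_0^1\chi''\,\|\Delta\|_\omega^2\,d\lambda .$$
Thus $h'(0)=J(\rho,\sigma,\sigma')$. Since $\omega\ge(1-\mu)\tau$, Fact 1(b) gives $h''(\mu)\le2\delta/(1-\mu)$. Taylor's formula for $h(1)$ proves the claim.

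**Claim 6.** *For every channel $\Lambda$ with positive definite outputs,*
$$\big|J(\rho,\sigma,\sigma')-J(\Lambda\rho,\Lambda\sigma,\Lambda\sigma')\big|\le2\sqrt{\delta\,\big(\Psi(\rho,\tau)-\Psi(\Lambda\rho,\Lambda\tau)\big)} .$$

For $\omega=\tau+\lambda\rho$, consider the bilinear form
$$b_\lambda(A,B)=\langle A,B\rangle_\omega-\langle\Lambda A,\Lambda B\rangle_{\Lambda\omega}.$$
It is positive semidefinite by Fact 1(c). Fact 1(b) gives $b_\lambda(\Delta,\Delta)\le\|\Delta\|_\omega^2\le\delta$. By two applications of Cauchy–Schwarz, the left side of the claim is at most
$$\int_0^1|\chi'|\sqrt{\delta\,b_\lambda(\rho,\rho)}\,d\lambda\le2\sqrt{\delta\int_0^1\chi\,b_\lambda(\rho,\rho)\,d\lambda}.$$
The last integral equals $\Psi(\rho,\tau)-\Psi(\Lambda\rho,\Lambda\tau)$, which proves the claim.

**The adversary.** Take the tester and $t$ from Fact 7, and the item $i$ from Fact 6. Call a position $a$ *good* if $c_a\le8S$, and *bad* otherwise. Fewer than $m/4$ positions are bad. Put
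$$w=\Big\lfloor\frac m{4t}\Big\rfloor\ge\frac m{8t},\qquad\beta=\frac{128\,tS}m+8\sqrt{\frac{2S\log_2(16t)}m}.$$
Assume for contradiction that $t\beta<1/1500$.

We mark $t$ positions, one after another. At a marked position the symbol is $i$ with probability $1/2$, and is otherwise uniform. All other symbols are uniform, and all choices are independent. Let $\rho_j$ be the state at time $j$ under the marks made so far.

The $k$-th mark begins a waiting period of $s_k\ge w$ positions, counting the mark itself, which ends at time $j_k$. Between waiting periods we skip only bad positions. Let $j_0=0$ and $e_k=\sum_{l\le k}(s_l-w)$. We maintain $j_k\le m$ and
$$\Psi(\rho_{j_k},\sigma_{j_k})+\frac{e_k}m\le k\beta. \tag{5.2}$$
This holds for $k=0$.

Suppose it holds for some $k<t$. The waiting periods have used $kw+e_k\le m/2$ positions, and fewer than $m/4$ positions are bad. So there is a good position after $j_k$. Mark the first one, $a$.

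For $u\ge1$, define
$$\rho(u)=\rho_{a+u-1},\qquad\sigma(u)=\sigma_{a+u-1},\qquad\sigma'(u)=\sigma^{a,i}_{a+u-1}$$
when $a+u-1\le m$. For larger $u$, let all three be maximally mixed. The three sequences evolve under the same channels. Write
$$\tau(u)=\frac{\sigma(u)+\sigma'(u)}2,\qquad U(u)=\Psi(\rho(u),\tau(u)),$$
and let $J(u)$ and $\delta(u)$ be the values of $J$ and $\delta$ on these states. Both $U$ and $\delta$ are nonincreasing, and $\sum_u\delta(u)\le c_a\le8S$.

The channel $(\Lambda_a+\Phi_{a,i})/2$ maps $\rho_{a-1}$ to $\rho(1)$ and $\sigma_{a-1}$ to $\tau(1)$. Hence $U(1)\le\Psi(\rho_{j_k},\sigma_{j_k})$.

Choose $s_{k+1}=s$ to minimize $U(s)+s/m$ over the integers $s\ge w$. Comparing with $w$ gives
$$U(s)+\frac{s-w}m\le\Psi(\rho_{j_k},\sigma_{j_k}). \tag{5.3}$$
Together with (5.2), this gives $e_{k+1}\le mk\beta\le m/4$. Therefore $j_{k+1}=a+s-1\le3m/4$.

Minimality also gives, for every $u\ge s$,
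$$U(u)-U(2u)\le U(s)-U(2u)\le2u/m. \tag{5.4}$$

Let $u_l=2^ls$ for $l\ge0$. At most $\log_2(16t)$ of these numbers are at most $m$, and $J(u)=0$ for $u>m$. Since $\delta$ is nonincreasing,
$$\sum_lu_l\,\delta(u_l)\le2\sum_u\delta(u)\le16S .$$
Telescoping $J$ along the $u_l$, and using Claim 6, (5.4) and Cauchy–Schwarz, we obtain
$$|J(s)|\le\sum_{l:\,u_l\le m}2\sqrt{\frac{2u_l\,\delta(u_l)}m}\le8\sqrt{\frac{2S\log_2(16t)}m}.$$
Also $\delta(s)\le8S/w\le64tS/m$. Claim 5 now gives
$$\Psi(\rho(s),\sigma(s))\le U(s)+\beta .$$
With (5.3), this proves (5.2) for $k+1$.

After $t$ marks, we have
$$\Psi(\rho_m,\sigma_m)\le\Psi(\rho_{j_t},\sigma_{j_t})\le t\beta<1/1500 .$$
By a Chernoff bound, the marked distribution is heavy for large $n$. Fact 7 and (5.1) then give a contradiction.

Therefore $t\beta\ge1/1500$. With $\kappa=t^2S/m$, this reads
$$128\kappa+8\sqrt{2\kappa\log_2(16t)}\ge1/1500 .$$
It follows that $S=\Omega\big(m/(t^2\log t)\big)=\Omega(n^{1-2/p}/\log n)$. ∎
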